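\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{mainTheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}

\begin{document}

\title[Almost primes and friable numbers along forms]{Almost primes and friable numbers along forms in any number of variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the values of any irreducible form of degree at least two, in any number of variables of size $X$, have level of distribution $X^{2-\eps}$ for well factorable weights. This is the exponent obtained by Greaves for binary forms. It follows that $x^3+y^3+z^3$ has at most two prime factors for $\gg X^3/\log X$ triples, and the same holds for every irreducible ternary cubic form with no fixed prime divisor. The proof rests on a large sieve inequality for exponential sums over a cone, which we derive from the dimension growth theorem.
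\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}\label{sec:intro}

Let $F\in\Z[x_1,\dots,x_n]$ be a form of degree $d$, let $\cB\subset\R^n$ be a compact box of positive volume, and write
\begin{equation*}
  g(q)=q^{-n}\,\#\{\y\in(\Z/q\Z)^n : F(\y)\equiv 0\ (q)\}.
\end{equation*}
If $F$ is irreducible over $\Q$ and has no fixed prime divisor, one expects that
\begin{equation}\label{eq:BH}
  \#\{\x\in\Z^n\cap X\cB : |F(\x)|\text{ is prime}\}\sim
  \fS\operatorname{vol}(\cB)\frac{X^n}{d\log X},
  \qquad \fS=\prod_p\frac{1-g(p)}{1-1/p}.
\end{equation}
For $F=x_1^3+x_2^3+x_3^3$ this is essentially Conjecture N of Hardy and Littlewood \cite{HL}, which is open. Heath-Brown's theorem on $x^3+2y^3$ \cite{HB01} shows that infinitely many primes are sums of three cubes, but it involves only $O(X^2)$ of the $X^3$ triples. Asymptotic formulas for prime values are known for binary cubic forms \cite{HB01,HBM} and certain incomplete norm forms \cite{May}. Destagnol and Sofos \cite{DS} proved \eqref{eq:BH} when the singular locus of $F$ has codimension greater than $\max(3,(d-1)2^{d-1})$, which for cubic forms requires at least nine variables.

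Our first result is a lower bound of the order in \eqref{eq:BH}, with almost primes in place of primes. There is no condition on the number of variables or on the singular locus.

\begin{mainTheorem}\label{thm:almost}
  Let $F$ be irreducible over $\Q$, of degree $d\ge 3$, with no fixed prime divisor, and let $\delta>0$. For $X$ sufficiently large, there are $\gg X^n/\log X$ points $\x\in\Z^n\cap X\cB$ such that $F(\x)$ has at most $d-1$ prime factors, counted with multiplicity, and none below $X^{1-\delta}$. In particular,
  \begin{equation}\label{eq:cubes}
    \#\{1\le x,y,z\le X : \Omega(x^3+y^3+z^3)\le 2\}\gg \frac{X^3}{\log X}.
  \end{equation}
\end{mainTheorem}

By Hua's lemma, $x_1^3+x_2^3+x_3^3=x_4^3+x_5^3+x_6^3$ has $O(X^{7/2+\eps})$ solutions with $1\le x_i\le X$. So \eqref{eq:cubes} and Cauchy's inequality give $\gg N^{5/6-\eps}$ integers up to $N$ which are sums of three positive cubes and have at most two prime factors.

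The standard approach to such questions applies to nonsingular $F$, for which Poisson summation and the bounds of Weil and Deligne give level of distribution $X^{2n/(n+1)-\eps}$. With the weighted sieve \cite[Chapter 5]{GrBook}, this produces values with at most $d-1$ prime factors (and fewer for large $d$) in every case except $n=d=3$. For a ternary cubic form the level is just short of the square root of the size of the values, and one only gets three prime factors. To our knowledge, the bound $d-1$ with this frequency is new for nonsingular ternary cubic forms and for singular forms in general.

The same method extends the theorem of Balog, Blomer, Dartyge and Tenenbaum \cite{BBDT} on friable values of binary forms. We write $P^+(m)$ for the largest prime factor of $m$.

\begin{mainTheorem}\label{thm:friable}
  Let $F$ be irreducible over $\Q$, of degree $d\ge3$, and let $\eps>0$. For $X$ sufficiently large,
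  \begin{equation*}
    \#\{\x\in\Z^n\cap X\cB : F(\x)\ne0,\ P^+(F(\x))\le X^{d-2+\eps}\}\gg X^n .
  \end{equation*}
  If $d=3$, the exponent $1+\eps$ may be replaced by $1-\delta$ for some $\delta>0$.
\end{mainTheorem}

For $d\ge4$ this is the exponent proved in \cite{BBDT} for $n=2$. For binary cubic forms that paper has the better exponent $1/\sqrt e+\eps$, which we do not reach.

Both results come from a bilinear estimate, which is the main theorem of the paper. Fix $w\in C_c^\infty(\R^n)$, put $\cX=X^n\int w$, and define $r(q)$ by
\begin{equation}\label{eq:rdef}
  \sum_{\substack{\x\in\Z^n\\ q\mid F(\x)}}w\Bigl(\frac{\x}{X}\Bigr)=g(q)\cX+r(q).
\end{equation}

\begin{mainTheorem}\label{thm:bilinear}
  Let $F$ be a nonconstant form with no linear factor over $\Q$. Let $X,Q_1,Q_2\ge1$, and let $a_1,a_2$ be complex sequences bounded by $1$. Then for every $\eps>0$,
  \begin{multline}\label{eq:bilinear}
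    \sum_{q_1\le Q_1}\sum_{q_2\le Q_2}\mu^2(q_1q_2)a_1(q_1)a_2(q_2)r(q_1q_2)\\
    \ll_{F,w,\eps} X^{n-1}(Q_1Q_2)^{\frac12+\eps}
    \Bigl(1+\frac{Q_1}{X}\Bigr)^{\frac{n-1}{2}}\Bigl(1+\frac{Q_2}{X}\Bigr)^{\frac{n-1}{2}}.
  \end{multline}
\end{mainTheorem}

The choice $Q_1=Q_2=X^{1-\eta}$ saves a power of $X$, so the values of $F$ have level $X^{2-2\eta}$ for well factorable weights. For binary forms the exponent $2$ is due to Greaves \cite{Gr71}, and when $Q_1,Q_2\le X$ our bound has the same shape as Daniel's \cite[Lemma 3.3]{Dan}. Their estimates hold with absolute values around $r(q)$, whereas ours needs the factorization. For nonsingular forms in many variables, larger factorable moduli can be treated by Heath-Brown's $q$-analogue of van der Corput's method \cite{HB94}.

Theorem \ref{thm:bilinear} also shows that the left side of \eqref{eq:BH} is at most $d+o(1)$ times the right side; see \S\ref{sec:almost}. The level $X^{2n/(n+1)}$ gives the factor $d(n+1)/n$.

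\subsection{Sketch of proof and discussion of earlier methods}\label{sec:sketch}

In this sketch we ignore coprimality conditions and factors of $X^\eps$. For $q\asymp Q$, Poisson summation gives
\begin{equation*}
  r(q)\approx X^n\sum_{0<|\bc|\le Q/X}S(\bc;q),\qquad
  S(\bc;q)=\frac1{q^n}\sum_{\substack{\y\ (q)\\ F(\y)\equiv0\ (q)}}e\Bigl(\frac{\bc\cdot\y}{q}\Bigr).
\end{equation*}
When $n=2$, the zeros of $F$ modulo a prime lie on boundedly many lines, and $S(\bc;q)$ is concentrated on a sparse set of $\bc$. This is the source of the level $X^2$. When $n\ge3$ and $F$ is nonsingular there is no such concentration. The sums have size about $q^{-(n+1)/2}$, so $\sum_{q\le Q}|r(q)|$ is bounded by about $Q^{(n+1)/2}$, which is acceptable for $Q<X^{2n/(n+1)}$. Estimating the sums one at a time cannot do better, and we look instead for cancellation over $q$.

Because $F$ is homogeneous, $S(\bc;q)$ is multiplicative in $q$ for fixed $\bc$. This is the property that brings Hasse--Weil $L$-functions into Hooley's conditional work on cubic forms \cite{Hoo}. Wang \cite{Wang} showed that a large sieve hypothesis, on average over $\bc$, can replace the Riemann hypothesis there. Leung and Pandey \cite{LP} obtained unconditional cancellation over the modulus, on average over the frequency, in a case where the sums are coefficients of $\mathrm{GL}_2$ automorphic forms. For a general form no automorphy is known. We use multiplicativity only to apply Cauchy's inequality, which bounds the left side of \eqref{eq:bilinear} by
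\begin{equation*}
  X^n\prod_{i=1,2}\Bigl(\sum_{0<|\bc|\le H}|T_i(\bc)|^2\Bigr)^{1/2},
  \qquad T_i(\bc)=\sum_{q\asymp Q_i}a_i(q)S(\bc;q),\quad H=\frac{Q_1Q_2}{X}.
\end{equation*}
If $Q_1,Q_2<X$, then $H$ is smaller than both $Q_1$ and $Q_2$. It is therefore enough to show that $\sum_{0<|\bc|\le H}|T(\bc)|^2$ is small when $H$ is smaller than the size $Q$ of the moduli. We do this in two steps.

First take $H=Q$. The mean square is then governed by the number of pairs of points $\y/q$, $\y'/q'$ of $\R^n/\Z^n$ within $1/Q$ of each other. Their difference is $\x/qq'$ with $|\x|\ll Q$, and homogeneity gives $qq'\mid F(\x)$. If $F(\x)\neq0$, then $\x$ essentially determines $q$ and $q'$, so there are $O(Q^n)$ such pairs. If $F(\x)=0$, then $q$ and $q'$ are free, but the dimension growth theorem leaves only $O(Q^{n-2})$ choices of $\x$. Both contributions are of the size of the diagonal, and we get $\sum_{|\bc|\le Q}|T(\bc)|^2\ll1$.

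This alone would only recover the trivial bound $X^n$. The saving comes from a second use of homogeneity: $S(k\bc;q)=S(\bc;q)$ when $(k,q)=1$. The values of $T$ on $0<|\bc|\le H$ are thus repeated about $Q/H$ times in $|\bc|\le Q$, and so they account for a proportion $O(H/Q)$ of the total. Lengthening a sum by inserting an auxiliary prime is a familiar device in the large sieve, found in Forti and Viola \cite{FV} and in Heath-Brown \cite{HB95}.

For nonsingular $F$, square root cancellation over $q$ for every $\bc$ would also give the level $X^2$. To go further along these lines one would need cancellation in the sum over $\bc$ as well.

\subsection{Structure of paper}

We collect the known results we need in \S\ref{sec:prelim}, prove the large sieve inequality in \S\ref{sec:LS}, and deduce Theorem \ref{thm:bilinear} in \S\ref{sec:bilinear}. In \S\ref{sec:squares} we show that $F(\x)$ is rarely divisible by the square of a prime of size about $X$, which lets us count prime factors with multiplicity. Theorems \ref{thm:friable} and \ref{thm:almost} are proved in \S\ref{sec:friable} and \S\ref{sec:almost}.

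\section{Notation}\label{sec:notation}

Bold letters denote vectors with $n$ coordinates, $|\x|$ is the maximum norm, and $\|\boldsymbol\theta\|$ is the distance from $\boldsymbol\theta$ to $\Z^n$ in this norm. We write $e(t)=e^{2\pi it}$ and $\widehat w(\boldsymbol\xi)=\int w(\x)e(-\x\cdot\boldsymbol\xi)\,d\x$. In a condition of summation, $q\sim Q$ means $Q\le q<2Q$. The letters $p$ and $\ell$ denote primes, and $\Omega(m)$ is the number of prime factors of $m\ne0$ with multiplicity. We put
\begin{equation*}
  P(z)=\prod_{p<z}p,\qquad V(z)=\prod_{p<z}(1-g(p)),
\end{equation*}
and $S(\bc;q)$ is the sum defined in \S\ref{sec:sketch}.

Throughout, $F$ is a nonconstant form with no linear factor over $\Q$, so that $n,d\ge2$. Implied constants may depend on $F$, $\cB$, $w$, $\delta$ and $\eps$. The value of $\eps>0$ may change from line to line.

\section{Preliminary lemmas}\label{sec:prelim}

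\subsection{Exponential sums over the cone}

\begin{lemma}\label{lem:S}
  If $(q_1,q_2)=1$ and $(k,q)=1$, then
  \begin{equation*}
    S(\bc;q_1q_2)=S(\bc;q_1)S(\bc;q_2),\qquad S(k\bc;q)=S(\bc;q).
  \end{equation*}
  Also $|S(\bc;q)|\le S(\mathbf 0;q)=g(q)$ and $g(p)\ll1/p$. For squarefree $q$ we have $g(q)\ll q^{-1+\eps}$.
\end{lemma}

\begin{proof}
  The zero set of $F$ modulo $q$ is stable under multiplication by units, which gives the second identity. For the first, write $\y=q_2\y_1+q_1\y_2$ with $\y_i$ running modulo $q_i$. Then $q_i\mid F(\y)$ if and only if $q_i\mid F(\y_i)$. Finally, $g(p)\le d/p$ unless $p$ divides every coefficient of $F$.
\end{proof}

\subsection{Integer zeros and local densities}

\begin{lemma}\label{lem:DG}
  For $Y\ge1$, there are $O(Y^{n-2+\eps})$ points $\x\in\Z^n$ with $|\x|\le Y$ and $F(\x)=0$.
\end{lemma}

\begin{proof}
  We may suppose that $F$ is irreducible over $\Q$, of degree at least $2$. If $F$ is not absolutely irreducible, each rational zero lies on all of the conjugate components of $F=0$. It therefore lies on a fixed affine variety of dimension at most $n-2$, and the bound is trivial.

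  Otherwise $n\ge3$, and we use the dimension growth theorem, whose proof was completed by Salberger \cite{Sal}: a geometrically integral projective variety $Z$ over $\Q$ of degree at least $2$ has $O_{Z,\eps}(Y^{\dim Z+\eps})$ rational points of height at most $Y$. This bounds the number of primitive zeros by $O(Y^{n-2+\eps})$. The lemma follows since $\sum_{k\le Y}(Y/k)^{n-2+\eps}\ll Y^{n-2+\eps}$.
\end{proof}

\begin{lemma}\label{lem:local}
  Suppose that $F$ is irreducible over $\Q$. There is a constant $C_F$ such that, for $z\ge2$,
  \begin{equation}\label{eq:mertens}
    \sum_{p<z}g(p)=\log\log z+C_F+O\Bigl(\frac1{\log z}\Bigr).
  \end{equation}
  If in addition $F$ has no fixed prime divisor, then $\fS$ converges to a positive number and
  \begin{equation}\label{eq:V}
    V(z)=\frac{\fS e^{-\gamma}}{\log z}\Bigl(1+O\Bigl(\frac1{\log z}\Bigr)\Bigr).
  \end{equation}
\end{lemma}

\begin{proof}
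  Let $K$ be the field of definition of a geometric component of $F=0$, and let $\nu(p)$ be the number of primes of $K$ of norm $p$. For all large $p$, exactly $\nu(p)$ geometric components of the reduction of $F=0$ are defined over $\mathbb F_p$. The Lang--Weil estimate \cite{LW} gives $g(p)=\nu(p)/p+O(p^{-3/2})$, and \eqref{eq:mertens} follows from the prime ideal theorem. If $g(p)<1$ for all $p$, we obtain \eqref{eq:V} by taking logarithms and comparing with Mertens' formula.
\end{proof}

\subsection{The linear sieve}

A sequence $\lambda$ is \emph{well factorable of level $D$} if it is bounded by $1$, is supported on $[1,D]$, and has the following property. Whenever $D=D_1D_2$ with $D_i\ge1$, we can write $\lambda=\lambda_1*\lambda_2$ with $\lambda_i$ bounded by $1$ and supported on $[1,D_i]$. By \eqref{eq:V}, the density $g$ satisfies the hypothesis of Iwaniec's linear sieve \cite{Iw80} (see also \cite[Lemma 2.2]{Wu}), which we use in the following form.

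\begin{lemma}\label{lem:sieve}
  Suppose that $F$ is irreducible with no fixed prime divisor. Let $0<\eta<1/8$ and $z\ge2$, and let $D=z^s$ with $2\le s\le3$. There are $O_\eta(1)$ well factorable sequences $\lambda_j^{\pm}$ of level $D$ for which the following holds. Let $\omega:\Z^n\to\R_{\ge0}$ have finite support, let $Y\ge0$, and put
  \begin{equation*}
    \cS(\omega,z)=\sum_{(F(\x),P(z))=1}\omega(\x),\qquad
    r_\omega(q)=\sum_{q\mid F(\x)}\omega(\x)-g(q)Y.
  \end{equation*}
  Then, with $E\ll\eta+\eta^{-8}(\log D)^{-1/3}$,
  \begin{align}
    \cS(\omega,z)&\le YV(z)\Bigl(\frac{2e^\gamma}{s}+E\Bigr)+\sum_j\sum_{q\mid P(z)}\lambda_j^+(q)r_\omega(q),\label{eq:upper}\\
    \cS(\omega,z)&\ge YV(z)\Bigl(\frac{2e^\gamma\log(s-1)}{s}-E\Bigr)-\sum_j\sum_{q\mid P(z)}\lambda_j^-(q)r_\omega(q).\label{eq:lower}
  \end{align}
\end{lemma}

Note that the sequences $\lambda_j^\pm$ do not depend on $\omega$ or $Y$.

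\section{A large sieve inequality for the cone}\label{sec:LS}

In this section we prove the mean value estimate described in \S\ref{sec:sketch}. The parameter $m$ will be used to remove a coprimality condition in \S\ref{sec:bilinear}.

\begin{proposition}\label{prop:LS}
  Let $H,Q\ge1$ and let $m$ be a positive integer. Let $a(q)$ be bounded by $1$ and supported on squarefree multiples of $m$, and put
  \begin{equation*}
    T(\bc)=\sum_{q\sim Q}a(q)S(\bc;q).
  \end{equation*}
  Then
  \begin{equation}\label{eq:LS}
    \sum_{0<|\bc|\le H}|T(\bc)|^2\ll\frac{Q^\eps}{m}\Bigl(\frac HQ+\frac{H^n}{Q^n}\Bigr).
  \end{equation}
\end{proposition}

We may suppose that $m<2Q$, since otherwise $T=0$.

\subsection{The range $H\ge Q$}\label{sec:long}

Fix a Schwartz function $\phi\ge0$ on $\R^n$ such that $\phi\ge1$ on $[-1,1]^n$ and $\widehat\phi$ is supported in $[-1,1]^n$. By Poisson summation,
\begin{equation*}
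  \sum_{\bc\in\Z^n}\phi\Bigl(\frac{\bc}{H}\Bigr)e(\bc\cdot\boldsymbol\theta)
  =H^n\sum_{\mathbf b\in\Z^n}\widehat\phi(H(\mathbf b-\boldsymbol\theta)).
\end{equation*}
This is $O(H^n)$, and it vanishes unless $\|\boldsymbol\theta\|\le1/H\le 1/Q$. Expanding the square, we find that
\begin{equation}\label{eq:toN}
  \sum_{|\bc|\le H}|T(\bc)|^2\le\sum_{\bc\in\Z^n}\phi\Bigl(\frac{\bc}{H}\Bigr)|T(\bc)|^2\ll\frac{H^n}{Q^{2n}}\,\mathcal N.
\end{equation}
Here $\mathcal N$ counts the quadruples $(q,q',\y,\y')$ in which $q,q'\sim Q$ are squarefree multiples of $m$, the vectors $\y,\y'$ are zeros of $F$ modulo $q,q'$ respectively, and $\|\y/q-\y'/q'\|\le1/Q$.

Given such a quadruple, put $h=(q,q')$, $q=hu$ and $q'=hu'$. Then $m\mid h$, the integers $h,u,u'$ are pairwise coprime, and $u,u'<2Q/h$. Since $\y/q-\y'/q'=(u'\y-u\y')/(huu')$, there is $\x\in\Z^n$ with
\begin{equation}\label{eq:x}
  \x\equiv u'\y-u\y'\pmod{huu'},\qquad |\x|\le\frac{huu'}{Q}\le\frac{4Q}{h}.
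\end{equation}
Modulo $u$ we have $F(\x)\equiv u'^dF(\y)\equiv0$, and similarly modulo $u'$. Hence $uu'\mid F(\x)$.

Conversely, suppose that $h,u,u',\x$ are given. Then \eqref{eq:x} determines $\y$ modulo $u$ and $\y'$ modulo $u'$. There are $h^ng(h)\ll h^{n-1+\eps}$ possibilities for $\y$ modulo $h$, and each of them determines $\y'$ modulo $h$. Therefore
\begin{equation*}
  \mathcal N\ll\sum_{\substack{h<2Q\\ m\mid h}}h^{n-1+\eps}\,\mathcal M\Bigl(\frac{4Q}{h}\Bigr),
\end{equation*}
where $\mathcal M(Y)$ is the number of $(\x,u,u')$ with $|\x|\le Y$, $1\le u,u'\le Y$ and $uu'\mid F(\x)$.

The points with $F(\x)\neq0$ contribute $O(Y^{n+\eps})$ to $\mathcal M(Y)$, by the divisor bound. Those with $F(\x)=0$ contribute $O(Y^{n-2+\eps}\cdot Y^2)$, by Lemma \ref{lem:DG}. Thus
\begin{equation*}
  \mathcal N\ll Q^{n+\eps}\sum_{\substack{h<2Q\\ m\mid h}}\frac1h\ll\frac{Q^{n+2\eps}}{m},
\end{equation*}
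and \eqref{eq:toN} gives \eqref{eq:LS} for $H\ge Q$.

\subsection{The range $H<Q$}

Put $K=Q/H$. If $K\le Q^\eps$, or if $Q$ is bounded in terms of $\eps$, then \eqref{eq:LS} follows from the case $H=Q$. Otherwise, let $\mathcal K$ be the set of primes in $(K/2,K]$ which do not divide $m$. A positive integer below $2Q$ has $O_\eps(1)$ prime factors exceeding $K/2$. In particular $\#\mathcal K\gg K/\log Q$.

Let $k\in\mathcal K$. By Lemma \ref{lem:S}, we have $S(\bc;q)=S(k\bc;q)$ if $k\nmid q$, while for squarefree $q=kq'$,
\begin{equation*}
  S(\bc;q)-S(k\bc;q)=\bigl(S(\bc;k)-g(k)\bigr)S(\bc;q').
\end{equation*}
Consequently
\begin{equation}\label{eq:dilate}
  T(\bc)=T(k\bc)+O\Bigl(\frac{|T_k(\bc)|}{K}\Bigr),\qquad
  T_k(\bc)=\sum_{q'\sim Q/k}a(kq')S(\bc;q').
\end{equation}
The coefficients of $T_k$ are again supported on squarefree multiples of $m$, and $Q/k\ge H\ge1$. Applying \S\ref{sec:long} with both parameters equal to $Q/k$ gives
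\begin{equation*}
  \sum_{0<|\bc|\le H}|T_k(\bc)|^2\ll\frac{Q^\eps}{m}.
\end{equation*}
We square \eqref{eq:dilate}, sum over $\bc$, and average over $k\in\mathcal K$, obtaining
\begin{equation*}
  \sum_{0<|\bc|\le H}|T(\bc)|^2\ll\frac{\log Q}{K}\sum_{k\in\mathcal K}\ \sum_{0<|\bc|\le H}|T(k\bc)|^2+\frac{Q^\eps}{mK^2}.
\end{equation*}
The vectors $k\bc$ satisfy $0<|k\bc|\le Q$, and each nonzero vector occurs $O_\eps(1)$ times among them. By \S\ref{sec:long} the double sum is $O(Q^\eps/m)$. Since $1/K=H/Q$, this completes the proof of Proposition \ref{prop:LS}. \qed

\section{Proof of Theorem \ref{thm:bilinear}}\label{sec:bilinear}

The right side of \eqref{eq:bilinear} increases with $Q_1$ and $Q_2$. It therefore suffices to bound the sum over dyadic ranges $q_i\sim Q_i$, which we call $\Sigma$. Splitting \eqref{eq:rdef} into residue classes and applying Poisson summation gives
\begin{equation}\label{eq:poisson}
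  r(q)=X^n\sum_{\bc\ne\mathbf0}\widehat w\Bigl(\frac{X\bc}{q}\Bigr)S(\bc;q).
\end{equation}

We first separate the variables in $\widehat w$. Put $C=Q_1Q_2/X$, and fix $\psi\in C_c^\infty(\R)$ equal to $1$ on $[0,\log4]$. The function $v\mapsto\psi(v)\widehat w(e^{-v}\bc/C)$ and its first two derivatives are $O((1+|\bc|/C)^{-n-2})$. By Fourier inversion, for $q_i\sim Q_i$,
\begin{equation*}
  \widehat w\Bigl(\frac{X\bc}{q_1q_2}\Bigr)=\int_\R W_{\bc}(\tau)\Bigl(\frac{q_1q_2}{Q_1Q_2}\Bigr)^{i\tau}d\tau,
  \qquad W_{\bc}(\tau)\ll\frac{(1+|\bc|/C)^{-n-2}}{1+\tau^2}.
\end{equation*}
We insert this into \eqref{eq:poisson} and factor $S(\bc;q_1q_2)$ by Lemma \ref{lem:S}. After doing so, we detect the condition $(q_1,q_2)=1$ by $\sum_{m\mid(q_1,q_2)}\mu(m)$. This gives
\begin{equation}\label{eq:sep}
  \Sigma\ll X^n\sum_{m<2Q_1}\int_\R\ \sum_{\bc\ne\mathbf0}\frac{|T_1(\bc)T_2(\bc)|}{(1+|\bc|/C)^{n+2}}\,\frac{d\tau}{1+\tau^2},
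\end{equation}
where the sums
\begin{equation*}
  T_j(\bc)=\sum_{\substack{q\sim Q_j\\ m\mid q}}\mu^2(q)a_j(q)q^{i\tau}S(\bc;q)
\end{equation*}
depend on $m$ and $\tau$.

Consider the terms with $H/2<|\bc|\le H$, where $H\ge1$ is a power of $2$, and write $H=\kappa C$. Then $H/Q_1=\kappa Q_2/X$ and $H/Q_2=\kappa Q_1/X$. By Cauchy's inequality and Proposition \ref{prop:LS},
\begin{equation*}
  \sum_{0<|\bc|\le H}|T_1(\bc)T_2(\bc)|\ll\frac{(Q_1Q_2)^\eps}{m}(\kappa+\kappa^n)\prod_{j=1,2}\Bigl(\frac{Q_j}{X}+\frac{Q_j^n}{X^n}\Bigr)^{1/2}.
\end{equation*}
The sum of $(\kappa+\kappa^n)(1+\kappa)^{-n-2}$ over the dyadic values of $H$ is $O(1)$, and the sum over $m$ in \eqref{eq:sep} costs a logarithm. The theorem follows from the inequality $t+t^n\le t(1+t)^{n-1}$ for $t\ge0$. \qed

\section{Square factors}\label{sec:squares}

From now on $F$ is irreducible over $\Q$ and $X$ is sufficiently large. Fixing all but one variable bounds the number of $\x$ with $p^2\mid F(\x)$ adequately for primes $p$ slightly below $X$. We need primes slightly above $X$. To reach them, we cover the box by planes which contain somewhat more than $X$ points each, and in each plane we use the lattice argument of Greaves \cite{Gr92}.

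\begin{proposition}\label{prop:squares}
  Let $\theta=1/(4n^2d)$. The number of $\x\in\Z^n\cap X\cB$ such that $p^2\mid F(\x)$ for some prime $p\in[X^{1/2},X^{1+\theta}]$ is $O(X^{n-\theta}\log X)$.
\end{proposition}

\begin{proof}
  Put $L=X^{1/(2nd)}$ and $U=(2L)^{1-1/n}$, and let $\mathcal V$ be the set of $\bv\in\Z^n$ with $|\bv|\le U$ and $F(\bv)\ne0$. For $\bv\in\mathcal V$, let $\Delta_{\bv}(\y)$ be the discriminant of the binary form
  \begin{equation*}
    G_{\bv,\y}(s,t)=F(s\bv+t\y).
  \end{equation*}
  Since $F$ is irreducible and $F(\bv)\ne0$, this is a nonzero polynomial in $\y$ of degree $d(d-1)$. It satisfies $\Delta_{\bv}(s\bv+t\y)=t^{d(d-1)}\Delta_{\bv}(\y)$. We discard the $\x$ for which $F(\x)=0$, or $\Delta_{\bv}(\x)=0$ for some $\bv\in\mathcal V$. There are $O(U^nX^{n-1})=O(X^{n-1/2})$ of them. Let $\mathcal E$ be the set of the remaining points counted in the proposition.

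  Let $\x\in\mathcal E$. There are $\gg L/\log X$ primes $\ell\in(L,2L]$ which do not divide $F(\x)$. For each of them the lattice $\Z\x+\ell\Z^n$ has determinant $\ell^{n-1}$, so by Minkowski's theorem it contains a vector $\bv$ with $0<|\bv|\le\ell^{1-1/n}$. Modulo $\ell$, this vector is a nonzero multiple of $\x$. Hence $\bv\in\mathcal V$, and
  \begin{equation*}
    \x=s\bv+\ell\y,\qquad (s,\ell)=1,\quad \y\in\Z^n,\quad \Delta_{\bv}(\y)\neq0.
  \end{equation*}
  Let $i$ be the first index with $|v_i|=|\bv|$. Replacing $(s,\y)$ by $(s+j\ell,\y-j\bv)$ for a suitable $j$, we may suppose that $0\le y_i<|\bv|$. Then $s\ll X/|\bv|$ and $|\y|\ll X/L$. The number of possible pairs $(\bv,\y)$ is therefore
  \begin{equation}\label{eq:planes}
    \ll U^{n+1}(X/L)^{n-1}\ll X^{n-1}L^{1-1/n}.
  \end{equation}

  Fix one such pair. We bound the number of coprime $(s,t)$ with $s\ll X$ and $|t|\le2L$ such that $p^2\mid G_{\bv,\y}(s,t)$ for some $p\in[X^{1/2},X^{1+\theta}]$. A sublattice of $\Z^2$ of index $N$ has $O(1+XL/N)$ points with coprime coordinates in this rectangle. Indeed, if its points in the rectangle are collinear then at most two have coprime coordinates, and otherwise the bound follows by triangulating their convex hull.

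  The coefficient of $s^d$ in $G_{\bv,\y}$ is $F(\bv)$, which is nonzero and $O(X^{1/4})$. So $p\nmid F(\bv)$, and hence $p\nmid t$. If $p\nmid\Delta_{\bv}(\y)$, Hensel's lemma places $(s,t)$ in one of at most $d$ lattices of index $p^2$. There are $O(1)$ other primes in our range, and for each of them $(s,t)$ lies in one of at most $d$ lattices of index $p$. The number of $(s,t)$ is thus
  \begin{equation}\label{eq:perplane}
    \ll\sum_{X^{1/2}\le p\le X^{1+\theta}}\Bigl(1+\frac{XL}{p^2}\Bigr)+X^{1/2}L\ll X^{1+\theta}.
  \end{equation}

  The pair $(\x,\ell)$ is determined by $(\bv,\y,s,\ell)$. From \eqref{eq:planes} and \eqref{eq:perplane} we obtain
  \begin{equation*}
    \frac{L}{\log X}\,\#\mathcal E\ll X^{n+\theta}L^{1-1/n},
  \end{equation*}
  and the result follows because $L^{1/n}=X^{2\theta}$.
\end{proof}

\section{Proof of Theorem \ref{thm:friable}}\label{sec:friable}

Choose $w$ supported in $\cB$, not identically zero, with $0\le w\le1$. Write $u(q)=\log q/\log X$. Put $J=6n+10$, and take parameters $0<\eta<1/200$ and $0<a\le\eta/(J+5)$. In this section, implied constants are independent of $\eta$ and $a$ unless this is indicated, and $X$ is large in terms of both. We use three sets of integers.
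\begin{enumerate}
\item $\mathcal L$ consists of the primes $\ell$ with $(J-2)a\le u(\ell)\le(J-1)a$.
\item $\mathcal M$ consists of the products $m=p_1p_2$ with $0.30\le u(p_1)\le0.31$ and $1-(J+1)a\le u(m)\le1-Ja$.
\item $\mathcal K$ consists of the products $k=k_0p_3p_4$ with $0.40\le u(p_3)\le0.41$ and $1-2a\le u(k)\le1-a$. Here $k_0\le X^{1/10}$ is squarefree, with all prime factors in $[X^\eta,X^{1/100}]$.
\end{enumerate}
These conditions force $0.68\le u(p_2)\le0.70$ and $0.48\le u(p_4)\le0.60$. So each product $\ell mk$ is squarefree, determines its factors, and has no prime factor above $X^{0.7}$.

By \eqref{eq:mertens}, the sum of $g(k_0)$ over all squarefree $k_0$ composed of primes in $[X^\eta,X^{1/100}]$ is $\asymp1/\eta$. With respect to these weights, the mean of $u(k_0)$ is at most the sum of $g(p)u(p)$ over those primes, which is at most $1/100+o(1)$. So the terms with $k_0\le X^{1/10}$ make up more than half of the sum. Applying \eqref{eq:mertens} to the other primes, we obtain
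\begin{equation}\label{eq:masses}
  \sum_{\ell\in\mathcal L}g(\ell)\gg1,\qquad \sum_{m\in\mathcal M}g(m)\asymp a,\qquad \sum_{k\in\mathcal K}g(k)\gg\frac a\eta .
\end{equation}

Let $R(\x)$ be the number of $(\ell,m,k)\in\mathcal L\times\mathcal M\times\mathcal K$ with $\ell mk\mid F(\x)$. Both $\ell m$ and $k$ are at most $X^{1-a}$, so Theorem \ref{thm:bilinear} shows that the sum of the remainders $r(\ell mk)$ is $o(X^n)$. By Lemma \ref{lem:DG}, the sum of $R(\x)$ over the zeros of $F$ in $X\cB$ is $O(X^{n-2+\eps}X^{2-2a})=o(X^n)$. Hence \eqref{eq:masses} gives
\begin{equation}\label{eq:Rlower}
  \sum_{F(\x)\ne0}w\Bigl(\frac{\x}{X}\Bigr)R(\x)\gg\frac{a^2}{\eta}X^n.
\end{equation}
If $\x\in X\cB$ and $F(\x)\ne0$, then $F(\x)$ has $O_a(1)$ prime factors exceeding $X^a$, so $R(\x)\ll_a1$. Thus there are $\gg_a X^n$ such points with $R(\x)>0$. For each of them
\begin{equation}\label{eq:cofactor}
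  |F(\x)|/(\ell mk)\ll X^{d-2+5a}.
\end{equation}
Taking $a\le\eps/6$ proves the first assertion.

Now let $d=3$. We bound the part of the sum in \eqref{eq:Rlower} in which $F(\x)$ has a prime factor $p\ge X^{1-a}$. If $\ell mk\mid F(\x)$, then $p\nmid\ell mk$, and $p\le X^{1+6a}$ by \eqref{eq:cofactor}. Writing $|F(\x)|=mpkk'$, we have $k'\ll X^{(J+4)a}$, so that
\begin{equation*}
  k'<X^{(J+5)a}\le X^\eta .
\end{equation*}
It follows that $k$ is the part of $|F(\x)|/(mp)$ composed of primes at least $X^\eta$. Also $\ell$ is the only prime of $\mathcal L$ dividing $k'$, since $2(J-2)>J+5$. So $k$ and $\ell$ are determined by $\x$, $m$ and $p$, and the part in question is at most
\begin{equation}\label{eq:bad}
  \sum_{m\in\mathcal M}\ \sum_{X^{1-a}\le p\le X^{1+6a}}\bigl(g(mp)\cX+r(mp)\bigr).
\end{equation}
By Theorem \ref{thm:bilinear} with $Q_1=X^{1-Ja}$ and $Q_2=X^{1+6a}$, the remainders contribute
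\begin{equation*}
  \ll X^{n-Ja/2+3na+\eps}=X^{n-5a+\eps}.
\end{equation*}
The main terms contribute $O(a^2X^n)$, by \eqref{eq:mertens} and \eqref{eq:masses}. If $\eta$ is a small enough constant, \eqref{eq:bad} is less than half of the sum in \eqref{eq:Rlower}. This leaves $\gg_aX^n$ points with $P^+(F(\x))<X^{1-a}$, and we may take $\delta=a$. \qed

\section{Proof of Theorem \ref{thm:almost}}\label{sec:almost}

We sift almost as far as $X$, and then use weights of Richert's type \cite{Ric} to remove the products of $d$ primes. Iwaniec's theorem on $n^2+1$ \cite{Iw78} is the model for combining such weights with a bilinear remainder term.

Keep $w$ as in \S\ref{sec:friable}, and set
\begin{equation*}
  t=\min(\delta,\theta),\qquad z=X^{1-t},\qquad y=X^{1+t},\qquad b(p)=1+t-\frac{\log p}{\log X},
\end{equation*}
where $\theta=1/(4n^2d)$. Note that $(n+2)t\le1/12$. Let $\omega(\x)=w(\x/X)$, and let $\omega_p$ be the restriction of $\omega$ to the points with $p\mid F(\x)$. Consider
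\begin{equation*}
  \mathcal W=\cS(\omega,z)-\frac{2}{5t}\sum_{z\le p<y}b(p)\cS(\omega_p,z)
  =\sum_{(F(\x),P(z))=1}\omega(\x)\Bigl(1-\frac2{5t}\sum_{\substack{z\le p<y\\ p\mid F(\x)}}b(p)\Bigr).
\end{equation*}

\subsection{Reduction to a lower bound for $\mathcal W$}

Every term of the last sum is at most $1$. Suppose that $\x\in X\cB$, that $(F(\x),P(z))=1$, and that $F(\x)$ is not divisible by $p^2$ for any $p\in[z,y)$. Since $b(p)\le0$ for $p\ge y$,
\begin{equation*}
  \sum_{\substack{z\le p<y\\ p\mid F(\x)}}b(p)\ge\sum_{p^j\,\|\,F(\x)}j\,b(p)
  =(1+t)\Omega(F(\x))-\frac{\log|F(\x)|}{\log X}.
\end{equation*}
If $\Omega(F(\x))\ge d$, this is at least $dt-O(1/\log X)\ge5t/2$, and the contribution of $\x$ to $\mathcal W$ is not positive. By Proposition \ref{prop:squares}, the number of points counted in Theorem \ref{thm:almost} is therefore at least $\mathcal W-O(X^{n-\theta}\log X)$. It remains to show that $\mathcal W\gg X^n/\log X$.

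\subsection{The lower bound sieve}\label{sec:lowerbound}

Let $0<\eta<t$. We apply \eqref{eq:lower} with $Y=\cX$ and $D=X^{2-2\eta}$, so that $s=2(1-\eta)/(1-t)\in[2,3]$. Write each $\lambda_j^-$ as $\lambda_1*\lambda_2$, with both factors supported on $[1,X^{1-\eta}]$, and let $a_i$ be the restriction of $\lambda_i$ to the divisors of $P(z)$. Theorem \ref{thm:bilinear} gives
\begin{equation*}
  \sum_{q\mid P(z)}\lambda_j^-(q)r(q)=\sum_{q_1,q_2}\mu^2(q_1q_2)a_1(q_1)a_2(q_2)r(q_1q_2)\ll X^{n-\eta+\eps}.
\end{equation*}
By \eqref{eq:V}, we have $2e^\gamma V(z)/s\sim2\fS/\log D$. Since $\eta$ may be taken arbitrarily small, it follows that
\begin{equation}\label{eq:S1}
  \cS(\omega,z)\ge\Bigl(\log\frac{1+t}{1-t}-o(1)\Bigr)\frac{\fS\cX}{\log X}\ge(2t-o(1))\frac{\fS\cX}{\log X}.
\end{equation}

\subsection{The upper bound sieve}

Put $D'=X^{1-(n+1)t}$ and $z'=\sqrt{D'}<z$. For $z\le p<y$ we have $\cS(\omega_p,z)\le\cS(\omega_p,z')$. We apply \eqref{eq:upper} to the latter with level $D'$ and $Y=g(p)\cX$, noting that $r_{\omega_p}(q)=r(pq)$ for $q\mid P(z')$. By \eqref{eq:V}, uniformly in $p$,
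\begin{equation*}
  \cS(\omega_p,z)\le\bigl(2+O(\eta)+o(1)\bigr)\frac{g(p)\fS\cX}{\log D'}+\sum_j\sum_{q\mid P(z')}\lambda_j^+(q)r(pq).
\end{equation*}
The sequences $\lambda_j^+$ do not depend on $p$. So Theorem \ref{thm:bilinear}, with $Q_1=y$ and $Q_2=D'$, gives
\begin{equation*}
  \sum_{z\le p<y}\ \sum_{q\mid P(z')}b(p)\lambda_j^+(q)r(pq)\ll X^{n+nt/2-(n+1)t/2+\eps}=X^{n-t/2+\eps}.
\end{equation*}
By \eqref{eq:mertens} and partial summation,
\begin{equation*}
  \sum_{z\le p<y}b(p)g(p)=\int_{1-t}^{1+t}(1+t-u)\frac{du}{u}+o(1)\le\frac{2t^2}{1-t}+o(1).
\end{equation*}
We have $(1-t)(1-(n+1)t)\ge1-(n+2)t\ge11/12$. Letting $\eta\to0$ again, we conclude that
\begin{equation}\label{eq:S2}
  \sum_{z\le p<y}b(p)\cS(\omega_p,z)\le\Bigl(\frac{48}{11}t^2+o(1)\Bigr)\frac{\fS\cX}{\log X}.
\end{equation}

Combining \eqref{eq:S1} and \eqref{eq:S2} gives
\begin{equation*}
  \mathcal W\ge\Bigl(2t-\frac{96}{55}t-o(1)\Bigr)\frac{\fS\cX}{\log X}\gg\frac{X^n}{\log X},
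\end{equation*}
which proves Theorem \ref{thm:almost}. For \eqref{eq:cubes}, take $\cB=[1/2,1]^3$ and note that $x^3+y^3+z^3$ is irreducible and takes the value $1$. \qed

\medskip

Finally, we justify the upper bound for prime values stated in \S\ref{sec:intro}. Take instead a nonnegative $w$ which is at least $1$ on $\cB$, with $\int w$ close to $\operatorname{vol}(\cB)$. Apply \eqref{eq:upper} with $z=X^{1-\eta}$ and $D=z^2$, and estimate the remainder as in \S\ref{sec:lowerbound}. There are only $O(zX^{n-1})$ points of $X\cB$ with $|F(\x)|<z$. Hence $|F(\x)|$ is prime for at most $(1+o(1))\fS\operatorname{vol}(\cB)X^n/\log X$ points of $X\cB$.

\end{document}
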